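\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[noend]{algpseudocode}
\newcommand{\ins}{\mathtt{insert}}
\newcommand{\nn}{\mathtt{nearest}}
\newcommand{\site}{\mathrm{site}}
\newcommand{\sites}{\mathrm{sites}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Optimal incremental Euclidean minimum spanning trees in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a set of points in the plane that grows by one point at a time, and ask for its Euclidean minimum spanning tree after every step. The fastest known solution, from the 1990s, spends $O(\log^2 n)$ amortized time on an insertion. We give a deterministic algorithm with $O(\log n)$ amortized insertion time. This is optimal, since computing the final tree alone takes $\Omega(n\log n)$ time in the algebraic computation tree model.

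The main step is a reduction. We show that the tree edges of a new point can be found with a constant number of ordinary nearest neighbor queries, each addressed either to an earlier version of the point set or to a subset of it. Every point joins only a constant number of these subsets and never leaves them.
\end{abstract}

\section{Introduction}

This paper is about maintaining the \emph{Euclidean minimum spanning tree} (EMST) of a growing set of points. Points $p_1,p_2,\ldots$ of the plane arrive online, in an arbitrary order. Let $P_t=\{p_1,\ldots,p_t\}$. We want to support the following operation:
\begin{itemize}
\item $\ins(p_t)$ --- report the edges that have to be added and removed to turn the EMST of $P_{t-1}$ into the EMST of $P_t$.
\end{itemize}

The EMST of $n$ given points can be computed in $O(n\log n)$ time~\cite{SH75}, and this is optimal in the algebraic computation tree model~\cite{SH75,BenOr83}. Insertions can be handled in $O(\log^2 n)$ amortized time, as described by Eppstein~\cite{Epp94,Epp00}. To our knowledge, the logarithmic gap between these bounds has remained open since then.

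We close the gap. The trees of all the sets $P_1,\ldots,P_n$ can be produced online in the same asymptotic time as the tree of $P_n$ alone.

\subsection{Related work}

The static algorithm of Shamos and Hoey~\cite{SH75} extracts the EMST from the Delaunay triangulation. This does not give fast updates, because every insertion may change a linear number of Delaunay edges.

The $O(\log^2 n)$ algorithm uses an observation of Yao~\cite{Yao82} instead. If the plane around a point is split into six cones, then only the nearest point in each cone can be its neighbor in the tree. These points are found with the logarithmic method of Bentley and Saxe~\cite{BS80}, applied to cone-restricted Voronoi diagrams. Both building the diagrams and searching in $O(\log n)$ of them cost $O(\log^2 n)$ time per point.

Eppstein~\cite{Epp94} obtained the same bound for an offline sequence of insertions and deletions. Online deletions can be supported in polylogarithmic time with a larger exponent, by a reduction to bichromatic closest pairs~\cite{Epp95}. See Wang~\cite{Wang26} for recent bounds.

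For nearest neighbor queries without cones, Iacono and Nekrich~\cite{IN25} recently improved on the logarithmic method. They obtained $O(\log n)$ query time with $O(\log^{1+\epsilon}n)$ amortized insertion time. Their method depends on the convexity of Voronoi cells, which cone-restricted diagrams lack.

\subsection{Our results}

We show a deterministic algorithm that performs any $n$ insertions in $O(n\log n)$ total time and space (Theorem~\ref{t:mst}). It has two parts.

The first part, which is our main contribution, avoids exact cone queries. Let $pq$ be a tree edge of length $r$ at the new point $p$. An ordinary nearest neighbor query misses $q$ only if some other point is closer to $p$. Let $s$ be the oldest such point. We prove that the younger of $q$ and $s$ could already recognize the length $r$ when it was inserted: up to a constant factor, $r$ was the distance to its nearest point in one of a few fixed cones.

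We therefore put each arriving point into a constant number of \emph{buckets}, one for each of these distances. A bucket collects nearby points with similar distances. Later, $q$ is found in one of two ways. Either it is the nearest point in a bucket close to $p$, or it is the nearest point among those inserted before such a bucket was created.

The fact that a point matters at only a few distances is known from static algorithms~\cite{AESW91,KLN99}. In the online setting these distances keep changing, possibly for many points at once. Querying old versions of the set lets us ignore the changes.

The second part is a data structure for the queries that this reduction needs:
\begin{itemize}
\item $\nn(x,t)$ --- which point of $P_t$ is nearest to $x$?
\end{itemize}
It has $O(\log n)$ query time and $O(\log n)$ amortized insertion time (Theorem~\ref{t:nn}). Its outline is due to Iacono and Nekrich~\cite{IN25}. We take from them the copying of separator sites from large Voronoi diagrams to small ones, the use of convex hulls to certify that a diagram can be skipped, and the jumps of doubling length. To remove the factor $\log^\epsilon n$, we prepare longer jumps on sparser copies of the diagrams and compute the certificates by intersecting polytopes in linear time.

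\subsection{Organization of this paper}

Section~\ref{s:prelim} fixes the notation and lists the known results that we use. The nearest neighbor structure is built in Section~\ref{s:nn}. Section~\ref{s:mst} contains the reduction and the main theorem, and uses Section~\ref{s:nn} only through Theorem~\ref{t:nn}. We end with some questions in Section~\ref{s:open}.

\section{Preliminaries}\label{s:prelim}

We work on a real RAM, and apply only arithmetic operations and comparisons to coordinates. We assume that the inserted points and the query points lie in $[0,1]^2$, and that all distances between inserted points are distinct. Thus the EMST is unique. Both assumptions can be removed by the usual symbolic scaling and perturbation. We call $p_a$ \emph{older} than $p_b$ if $a<b$. Two polygons \emph{overlap} if their interiors intersect.

\subsection{Envelopes}

Let $D=[-20,20]^2$. An \emph{envelope} is a concave, piecewise affine function on $D$. We store it as the subdivision of $D$ into \emph{faces}, that is, maximal convex polygons on which it is affine. Chazelle's linear-time algorithm for intersecting two convex polyhedra in $\mathbb R^3$ gives the following.

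\begin{lemma}[\cite{Cha92}]\label{l:min}
The pointwise minimum of two envelopes can be computed in time linear in their sizes. For each of its faces we also get a face of an input envelope from which it comes.
\end{lemma}

A set of \emph{sites} consists of some inserted points and the four \emph{dummy} points $(\pm10,0)$, $(0,\pm10)$. For a site $s$ and a set of sites $T$, define
\[
h_s(x)=\|s\|^2-2\langle s,x\rangle,\qquad F_T(x)=\min_{s\in T}h_s(x).
\]
The minimum is attained by the sites nearest to $x$. Hence $F_T$ is an envelope whose faces are the Voronoi cells of $T$, clipped to $D$. Each side of $D$ is an edge of the cell of a dummy point. For $x\in[0,1]^2$, every inserted point is closer to $x$ than every dummy point.

By joining each site to the corners of its cell, we get a triangulation $M(T)$ of $D$ with $O(|T|)$ triangles. We write $\site(\tau)$ for the site whose cell contains a triangle $\tau$, and $\sites(Y)$ for the set of sites of a set $Y$ of triangles.

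Point location in a triangulation with $b$ triangles takes $O(\log b)$ time after $O(b)$ preprocessing~\cite{Kir83}. Any $b$ non-overlapping triangles can be completed to a triangulation by a sweep, so they can be preprocessed in $O(b\log b)$ time. A query returns a closed triangle containing the query point, if there is one.

\subsection{Separators and range trees}

\begin{lemma}[\cite{Goo95}]\label{l:sep}
For a planar graph, one can compute in linear time a binary tree of vertex sets with the following properties. The root contains all vertices. An internal node of size $N$ is partitioned into a separator of size $O(\sqrt N)$ and two children of size at most $2N/3$, with no edges between the children. The leaves have constant size.
\end{lemma}

A \emph{range tree} stores points $(a,b)$ in the leaves of a search tree of height $O(\log n)$, ordered by $b$. Each node keeps the points of its subtree in a list ordered by $a$.

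\begin{lemma}[\cite{IA87,MN90}]\label{l:range}
A range tree can be maintained under insertions in $O(\log n)$ amortized time so that the following holds. For any $a_0$, the successor of $a_0$ in the list of the root is found in $O(\log n)$ time. Once $a_0$ has been located at a node, its successor in the list of a child is found in $O(1)$ time.
\end{lemma}

\subsection{Blocks}

As in~\cite{BS80}, we split the timeline into dyadic intervals. Let $2^i$ be the largest power of two that divides $t$. The \emph{block} $B_t$ consists of the points $p_a$ with $t-2^i<a\le t$, and its \emph{level} is $i$.

The \emph{predecessors} of $B_t$ are $B_{t-2^i}$ and the predecessors of that block. There are none if $t=2^i$. Their levels are greater than $i$ and strictly increase, and together with $B_t$ they partition $P_t$. The blocks $B_1,\ldots,B_n$ have total size $O(n\log n)$.

\section{The nearest neighbor data structure}\label{s:nn}

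When $p_t$ arrives, we build a structure for $B_t$, and we never change it afterwards. It depends only on $P_t$, so all old versions remain available.

A simple way to answer $\nn(x,t)$ is to locate $x$ in the Voronoi diagrams of $B_t$ and all its predecessors, which takes $O(\log^2 n)$ time. We speed this up as follows. Having located $x$ at level $i$, we move to some level $k>i$ and locate $x$ there in $O(k-i)$ time. On the way we certify that the levels in between contain nothing closer.

\subsection{Coarse copies of a Voronoi diagram}\label{s:coarse}

Fix an integer $i\ge0$ and a set $T$ of $O(2^i)$ sites. Let $F=F_T$ and $M=M(T)$. The \emph{steps} are the powers of two $j=1,2,4,\ldots$ with $j\le i$. Let $c$ be a large constant, to be fixed below.

Take the dual graph of $M$, remove the four triangles that have an edge on the boundary of $D$, and apply Lemma~\ref{l:sep}. The \emph{fence} $X_j$ consists of these four triangles and the separators of all nodes of size greater than $c^{2j}$. The \emph{$j$-pieces} are the highest nodes of size at most $c^{2j}$. We identify a piece $P$ with the closed union of its triangles, and write $|P|$ for their number.

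For any $z$, the nodes with sizes in $(z,3z/2]$ are disjoint. Summing the sizes of their separators over a geometric sequence of values $z$ gives
\begin{equation}\label{e:fence}
|X_j|\le 4+\gamma|T|/c^{j},
\end{equation}
where $\gamma$ is an absolute constant.

Triangles of different $j$-pieces share no edge. Hence every boundary edge of a $j$-piece belongs to a triangle of $X_j$. Moreover, a connected subset of $D$ that avoids the closed triangles of $X_j$ lies in a single $j$-piece.

Every $j$-piece is contained in a $2j$-piece. We store these inclusions as pointers, and each triangle points to the first piece that contains it. This takes $O(2^i)$ time. Afterwards we can find the $j$-piece of a triangle, or learn that the triangle is in $X_j$, in $O(j)$ time.

We approximate $F$ from both sides.
\begin{itemize}
\item For a set of triangles $Y\supseteq X_j$, the \emph{outer envelope} is $U_Y=F_{\sites(Y)}$. We have $U_Y\ge F$, with equality on the triangles of $Y$.
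\item The \emph{inner envelope} $I_j$ is the least concave function on $D$ that agrees with $F$ at the corners of the triangles of $X_j$. Since $F$ is concave, we have $I_j\le F$, with equality on the triangles of $X_j$.
\end{itemize}

\begin{lemma}\label{l:coarse}
In $O(j|Y|)$ time we can compute $U_Y$ and a triangulation of $D$ with $O(|Y|)$ triangles, on each of which $U_Y$ is affine. The triangulation contains the triangles of $Y$. Each of its other triangles lies in a known $j$-piece, and a $j$-piece $P$ contains $O(|P|)$ of its triangles. The same holds for $I_j$, with $Y=X_j$.
\end{lemma}
\begin{proof}
For a $j$-piece $P$, let $P'$ be the closed union of its triangles that are not in $Y$. Let $b\le3|P|$ be the number of boundary edges of $P'$. Each of these edges has a triangle of $Y$ on its other side. Thus the numbers $b$ sum to at most $3|Y|$, and we find the boundaries of all sets $P'$ in $O(j|Y|)$ time by scanning $Y$. We now show that both envelopes are determined on $P'$ by its boundary.

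Let $L$ be the set of sites of the triangles of $Y$ that share an edge with $P'$. We claim that $U_Y=\min_{s\in L}h_s$ on $P'$. By continuity, it suffices to consider a point $x$ interior both to $P'$ and to the face of some $h_s$ in $U_Y$. The site $s$ is a corner of a triangle of $Y$, so it is not interior to $P'$. Hence the segment $xs$ meets a boundary edge of $P'$ at some point $z$. Let $\tau\in Y$ be the triangle across that edge. The whole segment is interior to the face of $h_s$, so $U_Y=h_s$ near $z$. On the other hand, $U_Y=h_{\site(\tau)}$ on $\tau$. Therefore $s=\site(\tau)\in L$.

Next, let $Y=X_j$, so that $P'=P$. Let $I_P$ be the upper convex hull of the points $(v,F(v))$, where $v$ ranges over the endpoints of the boundary edges of $P$. We claim that $I_j=I_P$ on $P$. Clearly $I_P\le I_j$, and both are equal to $F$ on the boundary of $P$. For an interior point $x$ of $P$, write
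\[
x=\sum_a\lambda_av_a,\qquad I_j(x)=\sum_a\lambda_aF(v_a),
\]
as a convex combination of corners $v_a$ of fence triangles. No $v_a$ is interior to $P$, so there is $t_a\in(0,1]$ such that $z_a=x+t_a(v_a-x)$ lies on the boundary of $P$. By concavity,
\[
I_P(z_a)-I_j(x)=I_j(z_a)-I_j(x)\ge t_a\bigl(F(v_a)-I_j(x)\bigr).
\]
Take weights $\mu_a$ proportional to $\lambda_a/t_a$ that sum to $1$. Then $\sum_a\mu_az_a=x$, and $I_P(x)\ge\sum_a\mu_aI_P(z_a)\ge I_j(x)$.

In both cases the local function is computed in $O(b\log b)$ time by a three-dimensional convex hull algorithm. It is affine along each boundary edge of $P'$, so none of its edges crosses that boundary. A sweep therefore triangulates $P'$ into $O(b)$ suitable triangles in $O(b\log b)$ time. Note that $\log b=O(j)$. Finally, we obtain the faces of the envelope by merging adjacent coplanar triangles.
\end{proof}

\begin{lemma}\label{l:descent}
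In $O(2^i)$ time we can compute $U_{X_j}$ and $I_j$ for all steps $j$, together with a structure for the following task. Given a $j$-piece $P$ and a point $x$, it finds a triangle of $M$ in $P$ that contains $x$, or reports that $x\notin P$, in $O(j)$ time.
\end{lemma}
\begin{proof}
A $1$-piece has constant size. For $j>1$, consider the triangulation of Lemma~\ref{l:coarse} for $U_{X_{j/2}}$. For each $j$-piece $P$, we build a point location structure on the $O(|P|)$ triangles of this triangulation that lie in $P$.

If $x\in P$, then in $O(j)$ time we get either a triangle of $M$ or a $(j/2)$-piece containing $x$. In the latter case we recurse. The query time is $O(j+j/2+\ldots)=O(j)$.

By~\eqref{e:fence}, the preprocessing for step $j$ takes $O(j(1+2^i/c^{j/2}))$ time. This sums to $O(2^i)$.
\end{proof}

\subsection{The construction}

Let $B$ be a block of level $i$. For a step $j\le i$, let $R_j(B)$ be the set of predecessors of $B$ whose level $k$ satisfies $j/2<k-i\le j$. We store the structures of Section~\ref{s:coarse} for the set of sites
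\[
T(B)=B\;\cup\;\{\text{dummy points}\}\;\cup\;\bigcup_j\ \bigcup_{B'\in R_j(B)}\sites\bigl(X_j(B')\bigr).
\]
Here $X_j(B')$ is the fence of $M(T(B'))$. We write $F_B$ for $F_{T(B)}$. All inserted points in $T(B_t)$ belong to $P_t$.

\begin{lemma}\label{l:size}
If $c\ge 4\gamma+4$, then $|T(B)|\le10\cdot2^i$ for every block $B$ of level $i$.
\end{lemma}
\begin{proof}
We use induction on the time at which the block is built. There is at most one predecessor of level $i+d$, and it is used with a step $j\ge d$. The sites of its four boundary triangles are dummy points. By~\eqref{e:fence},
\[
|T(B)|\le2^i+4+\sum_{d\ge1}\gamma\cdot10\cdot2^{i+d}/c^{d}\le5\cdot2^i+10\cdot2^i\cdot\frac{2\gamma}{c-2}\le10\cdot2^i.\qedhere
\]
\end{proof}

We fix such a constant $c$, large enough that the leaves in Lemma~\ref{l:sep} have size at most $c^2$.

We now prepare the test for a step $j$. Form a set $Y$ by taking $X_j(B)$ and adding, for each site $s$ of each fence $X_j(B')$ with $B'\in R_j(B)$, one triangle of $M(T(B))$ whose site is $s$. Let $U=U_Y$, and let $\mathcal T_j$ be its triangulation from Lemma~\ref{l:coarse}. By~\eqref{e:fence} and Lemma~\ref{l:size}, the size of $\mathcal T_j$ and the sizes of all these fences are $O(m_j)$, where
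\[
m_j=j+2^{i-j}.
\]

The next lemma splits each triangle of $\mathcal T_j$ into a part where a predecessor can be skipped and a part where we know how to search in it.

\begin{lemma}\label{l:pocket}
Let $B'\in R_j(B)$. In $O(m_j)$ total time we can compute, for every $\Delta\in\mathcal T_j$, a closed convex polygon $K\subseteq\Delta$, possibly empty, and at most three $j$-pieces of $B'$, such that:
\begin{enumerate}
\item $F_B\le F_{B'}$ on $K$,
\item the closure of $\Delta\setminus K$ is covered by these pieces,
\item $K$ has $O(c^{2j})$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ be the inner envelope of $B'$ for step $j$. Compute $G=\min(U,I)$ by Lemma~\ref{l:min}. We call a face of $G$ \emph{safe} if it comes from $U$, or from a face of $I$ that overlaps a triangle of $X_j(B')$.

In both cases, $G=h_s$ on the face for some $s\in\sites(Y)$. Since $G\le U\le h_s$, we have $G=U$ there, and so
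\[
F_B\le U=G\le I\le F_{B'}
\]
on every safe face. It also follows that each safe face lies in a face of $U$, and that each face of $U$ contains at most one safe face.

An unsafe face lies in a face of $I$ whose interior avoids the fence of $B'$. Therefore it lies in a single $j$-piece of $B'$, which we know from Lemma~\ref{l:coarse}. As the faces of $G$ cover $D$, the union $W$ of the safe faces contains all triangles of $X_j(B')$.

Let $K$ be the intersection of $\Delta$ with the safe face that overlaps it, or the empty set if there is no such face. This gives property~1.

Each edge of $\mathcal T_j$ lies in at most two faces of $U$, so it meets the boundaries of the safe faces of these faces in $O(1)$ points or segments. Hence the overlay of $\mathcal T_j$ with the safe faces has size $O(m_j)$. We compute it in $O(m_j)$ time. For each safe face, we find one of its corners by scanning the triangles of the enclosing face of $U$, and then walk along its boundary.

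Group the regions of the overlay that lie outside $W$ into maximal sets connected through common edges. We call these sets \emph{pockets}. The interior regions and edges of a pocket form a connected set that avoids $W$, and thus the fence. Hence a pocket lies in one $j$-piece of $B'$. Since $W$ contains the four boundary triangles, every pocket has an edge on a safe face. The unsafe face of $G$ on the other side of this edge tells us the piece. So we label all regions with their pieces in linear time.

Every point of the interior of $\Delta$ outside $K$ is separated from $K$ by an open halfplane, and this halfplane contains a corner of $\Delta$. Thus the interior of $\Delta$ with $K$ removed has at most three components, one for each corner outside $K$. Their labels give property~2.

Finally, an edge of $K$ that is not on the boundary of $\Delta$ borders an unsafe face in one of these three pieces. Different edges border different faces, and these come from different faces of $I$. By Lemma~\ref{l:coarse}, a piece contains $O(c^{2j})$ faces of $I$. This gives property~3.
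\end{proof}

Fix $\Delta\in\mathcal T_j$. Let $B^1,\ldots,B^w$ be the blocks of $R_j(B)$ in order of increasing level, where $w\le j$. Let $K_1,\ldots,K_w$ be their polygons from Lemma~\ref{l:pocket}.

We compute the nested convex polygons $K_1\cap\ldots\cap K_a$ for $a=1,\ldots,w$. Their boundaries do not cross. We triangulate $\Delta$ along these boundaries and build a point location structure. For $x\in\Delta$, it gives one of the following answers in $O(j)$ time:
\begin{itemize}
\item $x$ lies in all of $K_1,\ldots,K_w$, or
\item an index $a$ such that $x$ lies in $K_1,\ldots,K_{a-1}$ and in the closure of $\Delta\setminus K_a$.
\end{itemize}

We also build a point location structure for the triangles of $\mathcal T_j$ in each $j$-piece of $B$, and one for the whole of $M(T(B))$.

\begin{lemma}\label{l:build}
The structure for a block of level $i$ is built in $O(2^i)$ time.
\end{lemma}
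\begin{proof}
With each block we also keep the envelope of its own points and the dummy points. The block $B_t$ is the union of $\{p_t\}$ and the blocks $B_{t-1},B_{t-2},B_{t-4},\ldots,B_{t-2^{i-1}}$, whose sizes grow geometrically. So we get this envelope in $O(2^i)$ time by Lemma~\ref{l:min}.

To get $F_B$, we merge it with the stored envelopes $U_{X_j}$ of the blocks in the sets $R_j(B)$. There are at most $i$ of them, and the one at level $i+d$ has size $O(1+2^{i-d})$. Merging them in order of decreasing level takes $O(2^i+i^2)$ time. The structures of Section~\ref{s:coarse} and the point location structure for $M(T(B))$ take $O(2^i)$ time.

Now consider a step $j$. Computing $\mathcal T_j$, its point location structures, and all polygons $K$ takes $O(jm_j)$ time. If the polygons of a triangle $\Delta$ have $b$ edges in total, then the nested polygons have $O(jb)$ edges. They are computed and preprocessed in $O(j^2b)$ time, since $\log(jb)=O(j)$. The numbers $b$ sum to $O(jm_j)$, so step $j$ costs $O(j^3m_j)$.

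The lemma follows, as $\sum_{j\le i}j^3(j+2^{i-j})=O(2^i)$.
\end{proof}

\subsection{Answering $\nn$ queries}

To answer $\nn(x,t)$, we first locate $x$ in $M(T(B_t))$. Suppose that we are at a block $B$ of level $i$ and know a triangle $\tau$ of $M(T(B))$ that contains $x$. We record $\site(\tau)$ and go through the steps $j=1,2,4,\ldots$ of $B$, doing the following.
\begin{enumerate}
\item We find a triangle $\Delta\in\mathcal T_j$ that contains $x$. If $\tau\in X_j(B)$, then $\Delta=\tau$. Otherwise, we search in the $j$-piece of $\tau$.
\item We query the structure of $\Delta$. If $x$ lies in all its polygons, we go to the next step.
\item Otherwise, we get a block $B^a$ and at most three of its $j$-pieces, one of which contains $x$. We locate $x$ in $M(T(B^a))$ by Lemma~\ref{l:descent} and continue from $B^a$.
\end{enumerate}
If the steps are exhausted, we take the first predecessor of $B$ that is in none of the sets $R_j(B)$. We locate $x$ in its triangulation from scratch and continue from there. If there is no such predecessor, we return the recorded site nearest to $x$.

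\begin{lemma}\label{l:query}
The above procedure answers $\nn(x,t)$ in $O(\log n)$ time.
\end{lemma}
\begin{proof}
A block $B'$ is skipped only if $x$ lies in one of its polygons $K$. Then $F_B(x)\le F_{B'}(x)$, so the site recorded at $B$ is at least as close to $x$ as every point of $B'$. The visited and skipped blocks partition $P_t$, and each recorded site is a point of $P_t$. Hence the answer is correct.

Step $j$ takes $O(j)$ time. Suppose that we leave level $i$ for level $k$ during step $j$. Then we have spent $O(j)$ time at level $i$, and $k-i>j/2$.

Suppose instead that we leave after exhausting the steps. The largest step, if there is one, exceeds $i/2$. So $k-i>i/2$, and the time spent, including the new point location, is $O(k)=O(k-i)$.

The costs of all moves thus telescope to $O(\log n)$. The first point location and the last block take $O(\log n)$ time as well.
\end{proof}

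Lemmas~\ref{l:build} and~\ref{l:query}, with the bound on the total size of the blocks, give the following.

\begin{theorem}\label{t:nn}
There is a deterministic data structure that performs $n$ insertions in $O(n\log n)$ total time, and answers $\nn(x,t)$ for any current or past version $t$ in $O(\log n)$ worst-case time.
\end{theorem}

\section{Maintaining the minimum spanning tree}\label{s:mst}

In this section we find, for each new point, a set of $O(1)$ \emph{candidates} that contains all its neighbors in the new tree. We use the standard consequence of the cycle property:
\begin{equation}\label{e:lune}
\text{if $pq$ is an edge of the EMST, then no point is closer than $\|p-q\|$ to both $p$ and $q$.}
\end{equation}

\subsection{The scales of a point}

Cover the plane with $64$ closed cones with apex at the origin, each of angle $2\pi/64$. Two unit vectors in the same cone are at distance less than $1/10$.

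Consider a cone $C$ such that $p_t+C$ contains a point older than $p_t$. Let $\delta$ be the distance from $p_t$ to the nearest such point. We assign to $p_t$ a number $\rho\in[\delta/2,\delta]$, which we call a \emph{scale} of $p_t$. Thus a point has at most $64$ scales. They are computed when the point arrives and are never updated.

\begin{lemma}\label{l:scales}
The scales of a new point can be computed in $O(\log n)$ amortized time.
\end{lemma}
\begin{proof}
Fix $C$, and use the unit vectors along its two sides as a basis. If a vector has coordinates $a,b\ge0$, then its length is between $\max(a,b)$ and $2\max(a,b)$. Let $p_t=(a_0,b_0)$. We take as $\rho$ the minimum of $\max(a-a_0,b-b_0)$ over the older points with $a\ge a_0$ and $b\ge b_0$.

We keep the points in the range tree of Lemma~\ref{l:range}, and store in each node the largest $b$ in its subtree. Let $(a_1,b_1),(a_2,b_2),\ldots$ be the points with $b\ge b_0$, ordered by $b$. Define
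\[
\beta_l=b_l-b_0,\qquad \mu_l=\min\{a_k-a_0: 1\le k\le l,\ a_k\ge a_0\},
\]
where the minimum of the empty set is $\infty$. Then $\rho=\min_l\max(\mu_l,\beta_l)$.

The sequence $\mu_l$ is nonincreasing and the sequence $\beta_l$ is nondecreasing. Hence $\rho=\min(\mu_{l-1},\beta_l)$ for the first $l$ with $\mu_l\le\beta_l$. If there is no such $l$, then $\rho$ is the last $\mu_l$. The value $\infty$ means that the cone is empty.

To find $l$, we scan from left to right the $O(\log n)$ subtrees that partition these points, and descend into the first one at whose end the inequality holds. To extend the current prefix by a whole subtree, we only need its largest $b$ and the successor of $a_0$ in its list. So each of the $O(\log n)$ visited nodes takes constant time.
\end{proof}

We need one geometric fact. It says that a long chord of a disk is surrounded by a cone that initially stays in the disk.

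\begin{lemma}\label{l:chord}
Let $x,y$ lie in the closed disk with center $p$ and radius $r$, and let $\|y-x\|\ge r$. Let $u=(y-x)/\|y-x\|$, and let $v$ be a unit vector with $\|v-u\|\le1/4$. Then $x+\theta v$ lies in the open disk for all $0<\theta<r/2$.
\end{lemma}
\begin{proof}
Let $f(z)=\|z-p\|^2-r^2$ and $\ell=\|y-x\|$. From $f(y)=f(x)+2\ell\langle u,x-p\rangle+\ell^2\le0$ we get $2\langle u,x-p\rangle\le-f(x)/\ell-\ell$. Moreover, $2\langle v-u,x-p\rangle\le r/2$. Therefore
\[
f(x+\theta v)=f(x)+2\theta\langle v,x-p\rangle+\theta^2\le f(x)\Bigl(1-\frac\theta\ell\Bigr)-\theta\Bigl(\ell-\frac r2-\theta\Bigr)<0.\qedhere
\]
\end{proof}

For the rest of this section, let $p=p_t$, let $pq$ be an edge of the EMST of $P_t$, and let $r=\|p-q\|$. A \emph{blocker} is a point of $P_{t-1}$ at distance less than $r$ from $p$. By~\eqref{e:lune}, every blocker $s$ satisfies $r\le\|s-q\|<2r$.

\begin{lemma}\label{l:who}
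The point $p$ has a scale in $[r/2,r]$. Moreover, if blockers exist and $s$ is the oldest one, then the following hold.
\begin{enumerate}
\item If $q$ is older than $s$, then $s$ has a scale in $[r/4,3r]$.
\item If some point $s'$ older than $q$ satisfies $\|s'-s\|\le r/16$, then $q$ has a scale in $[r/4,3r]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a cone at $p$ that contains $q$. Its angle is less than $\pi/3$, so a blocker in this cone would be closer than $r$ to $q$, contradicting~\eqref{e:lune}. Thus $\delta=r$ for this cone.

For the first item, consider a cone at $s$ that contains $q$. By Lemma~\ref{l:chord} with $x=s$ and $y=q$, all points of this cone at distance less than $r/2$ from $s$ are closer than $r$ to $p$. No point older than $s$ lies there, because $s$ is the oldest blocker. The cone does contain the older point $q$, so $r/2\le\delta<2r$.

For the second item, consider a cone at $q$ that contains $s'$. The unit vectors from $q$ towards $s$ and towards $s'$ differ by at most $2\|s'-s\|/\|s-q\|\le1/8$. Hence every unit vector of the cone is within $1/8+1/10<1/4$ of the direction towards $s$. By Lemma~\ref{l:chord} with $x=q$ and $y=s$, all points of the cone at distance in $(0,r/2)$ from $q$ are closer than $r$ to $p$. By~\eqref{e:lune}, no inserted point lies there. The cone contains the older point $s'$, so $r/2\le\delta\le3r$.

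In each case, the scale of the cone lies in $[\delta/2,\delta]$.
\end{proof}

\subsection{Buckets}

We group points that have similar positions and similar scales. To do this using only comparisons, we round numbers to representatives that are chosen online.

We keep a set $\Lambda$ of positive numbers and, for each $\lambda\in\Lambda$, two sets of numbers $A^1_\lambda$ and $A^2_\lambda$. For each scale $\rho$ of a new point $(z_1,z_2)$, we do the following.
\begin{enumerate}
\item We pick $\lambda\in\Lambda\cap[\rho/2,2\rho]$. If there is none, we add $\lambda=\rho$ to $\Lambda$.
\item For $e=1,2$, we pick $\xi_e\in A^e_\lambda$ with $|\xi_e-z_e|\le\lambda/300$. If there is none, we add $\xi_e=z_e$ to $A^e_\lambda$.
\item We put the point into the \emph{bucket} $(\lambda,\xi_1,\xi_2)$, unless it is already there.
\end{enumerate}
The sets of numbers and the nonempty buckets are stored in balanced search trees. Each bucket remembers its oldest point and keeps its points in its own copy of the structure of Theorem~\ref{t:nn}.

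By construction, the elements of $\Lambda$ differ by factors greater than $2$, and the elements of $A^e_\lambda$ differ by more than $\lambda/300$. The points of a bucket are within distance $\lambda/100$ of each other.

We call a bucket $(\lambda,\xi_1,\xi_2)$ \emph{close} to $p$ if, for some scale $\rho$ of $p$, we have $\rho/8\le\lambda\le12\rho$ and $\|(\xi_1,\xi_2)-p\|_\infty\le3\rho$. For each $\rho$ there are $O(1)$ such values $\lambda$, and for each of them $O(1)$ values $\xi_1$ and $\xi_2$. So there are $O(1)$ close buckets, and we list them in $O(\log n)$ time.

\begin{lemma}\label{l:bucket}
Suppose that $z\in P_{t-1}$ satisfies $\|z-p\|\le r$ and has a scale in $[r/4,3r]$. Then $z$ belongs to a bucket that is close to $p$ and has diameter at most $r/16$.
\end{lemma}
\begin{proof}
The bucket $(\lambda,\xi_1,\xi_2)$ chosen for that scale has $r/8\le\lambda\le6r$. Its diameter is at most $6r/100<r/16$.

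By Lemma~\ref{l:who}, $p$ has a scale $\rho$ with $\rho\le r\le2\rho$. Then $\rho/8\le\lambda\le12\rho$, and $\|(\xi_1,\xi_2)-p\|_\infty\le r+\lambda/300\le3\rho$.
\end{proof}

We also keep all points in one global copy of the structure of Theorem~\ref{t:nn}. Before $p=p_t$ is added to any structure, we compute its candidates. They are:
\begin{itemize}
\item $\nn(p,t-1)$, if $t>1$,
\item for each bucket close to $p$, the point of the bucket nearest to $p$,
\item for each bucket close to $p$ whose oldest point is $p_a$ with $a>1$, the point $\nn(p,a-1)$.
\end{itemize}

\begin{lemma}\label{l:cand}
Every neighbor $q$ of $p$ in the EMST of $P_t$ is a candidate.
\end{lemma}
\begin{proof}
If there are no blockers, then $q=\nn(p,t-1)$. Otherwise, let $s$ be the oldest blocker.

First assume that $q$ has a scale in $[r/4,3r]$. By Lemma~\ref{l:bucket}, $q$ belongs to a close bucket of diameter at most $r/16$. By~\eqref{e:lune}, no point of this bucket is closer to $p$ than $q$ is. So $q$ is a candidate of the second kind.

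Now assume that $q$ has no such scale. By item~2 of Lemma~\ref{l:who}, no point within distance $r/16$ of $s$ is older than $q$. In particular, $q$ is older than $s$. By item~1 of Lemma~\ref{l:who} and by Lemma~\ref{l:bucket}, $s$ belongs to a close bucket of diameter at most $r/16$.

Let $p_a$ be the oldest point of that bucket. It is within distance $r/16$ of $s$, so it is not older than $q$. It is also different from $q$, since $\|s-q\|\ge r$. Hence $q\in P_{a-1}$. On the other hand, $s$ is not older than $p_a$, so $P_{a-1}$ contains no blocker. Therefore $q=\nn(p,a-1)$ is a candidate of the third kind.
\end{proof}

It remains to update the tree. By the cycle property, an edge of the new EMST that is not incident to $p$ belongs to the old EMST. By Lemma~\ref{l:cand}, the new EMST is therefore the minimum spanning tree of the graph formed by the old EMST and the edges from $p$ to its candidates.

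We store the EMST in a dynamic tree~\cite{ST83} and add these $O(1)$ edges one by one. Whenever an edge closes a cycle, we remove the longest edge of the cycle. Each such operation takes $O(\log n)$ time.

Altogether, an insertion computes the scales of the new point, makes $O(1)$ nearest neighbor queries and $O(1)$ operations on search trees and dynamic trees, and adds the point to at most $65$ structures of Theorem~\ref{t:nn}. The total size of these structures' point sets is $O(n)$, so their insertions take $O(n\log n)$ time in total. Appendix~\ref{a:code} summarizes the procedure.

\begin{theorem}\label{t:mst}
There is a deterministic algorithm that maintains the Euclidean minimum spanning tree of a planar point set under online insertions in $O(\log n)$ amortized time per insertion, using $O(n\log n)$ space.
\end{theorem}

\section{Open problems}\label{s:open}

Our result covers insertions only. Both the scales and the oldest points of the buckets rely on the fact that no point disappears. Can $O(\log n)$ time per update be reached when the sequence also contains deletions but is known in advance? Theorem~\ref{t:mst} does not improve the $O(\log^2 n)$ bound of~\cite{Epp94} for that problem.

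The space bound comes from the old versions of the nearest neighbor structure and from the range trees. We do not know whether linear space is enough, or whether the time bound can be made worst-case.

Finally, the EMST in three dimensions has recently been computed in near-linear time~\cite{CMD26}. Can it be maintained under insertions in polylogarithmic time?

\appendix
\section{Omitted pseudocode}\label{a:code}

\begin{algorithmic}[1]
\Procedure{Insert}{$p_t$}
  \State compute the scales of $p_t$ \Comment{Lemma~\ref{l:scales}}
  \State $Q:=\emptyset$
  \If{$t>1$}
    \State add $\nn(p_t,t-1)$ to $Q$
  \EndIf
  \For{each nonempty bucket close to $p_t$}
    \State add to $Q$ the point of the bucket nearest to $p_t$
    \State $a:=$ the index of the oldest point of the bucket
    \If{$a>1$}
      \State add $\nn(p_t,a-1)$ to $Q$
    \EndIf
  \EndFor
  \For{$q\in Q$}
    \State add the edge $p_tq$ to the tree
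    \If{it closes a cycle}
      \State remove the longest edge of the cycle
    \EndIf
  \EndFor
  \State report the net change of the tree
  \State add $p_t$ to the global nearest neighbor structure and to the range trees
  \For{each scale $\rho$ of $p_t$}
    \State put $p_t$ into the bucket chosen for $\rho$
  \EndFor
\EndProcedure
\end{algorithmic}

\end{document}
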